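\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Dis}{\mathrm{Dis}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1. #2.}}

\begin{document}

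\title{The $\ell^2$ distortion exponent of random triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth exponent of the least distortion with which a uniform $n$-vertex triangulation of the sphere embeds into Hilbert space. With probability tending to $1$, this distortion lies between $c(\log n)^{1/4}$ and $C(\log n)^{1/4}(\log\log n)^2$. The lower bound removes the loss in the exponent from a theorem of Miller, Ransford and Yip. The upper bound answers their question by showing that a typical triangulation embeds much better than the worst planar graph.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

For a finite metric space $(X,d)$, let $\Dis(X)$ be the least $L\ge1$ such that some map $f\colon X\to\ell^2$ satisfies
\[ d(x,y)/L\le\|f(x)-f(y)\|\le d(x,y)\qquad\text{for all }x,y\in X.\]
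For spaces with $n$ points, the worst case is understood in several classes.
\begin{itemize}
\item Every metric space has distortion $O(\log n)$, by a theorem of Bourgain \cite{Bou}.
\item Planar graphs have distortion $O(\sqrt{\log n})$, by a theorem of Rao \cite{Rao}. Newman and Rabinovich \cite{NR} showed that the diamond graphs attain this order.
\item Trees have distortion $O(\sqrt{\log\log n})$, by a theorem of Matou\v{s}ek \cite{Mat}.
\end{itemize}

Miller, Ransford and Yip \cite{MRY} asked where a typical planar map lies on this scale. They proved that, for each $\delta>0$, a uniform triangulation with $n$ vertices has distortion at least $(\log n)^{1/4-\delta}$ with probability tending to $1$. They left open whether the true order is that of Rao's bound. To our knowledge, theirs and Rao's are the best bounds so far. In this paper we improve both, and show that the correct exponent is $1/4$.

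\subsection{Main result}

Let $\CT_n$ be uniform among the rooted triangulations of the sphere with $n$ vertices, loops and multiple edges being permitted (Type~I). We give its vertex set the graph distance $d$. ``With high probability'' means with probability tending to $1$ as $n\to\infty$.

\begin{theorem}\label{thm:main}
There are constants $c,C>0$ such that, with high probability,
\[ c(\log n)^{1/4}\le\Dis(\CT_n)\le C(\log n)^{1/4}(\log\log n)^2.\]
\end{theorem}

We do not know whether a factor involving $\log\log n$ is needed.

The upper bound rests on an estimate for paths which are almost geodesics. A path $\gamma=(\gamma_0,\dots,\gamma_\ell)$ need not be simple. Its \emph{span} is $d(\gamma_0,\gamma_\ell)$, and its \emph{excess} is its length $\ell$ minus its span.

\begin{theorem}[Stability of geodesics]\label{thm:stab}
There is a constant $C$ such that, with high probability, the following holds in $\CT_n$ for all $0<\eps\le1/2$ and $8/\eps\le r\le T$. Let $\gamma,\gamma'$ be any two paths with the same endpoints, with span $R$ and with excess at most $E$. Suppose that $\gamma$ can be cut into pieces of length at most $T$ whose endpoints lie on $\gamma'$. Then
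\[\#\{i:d(\gamma_i,\gamma')>r\}\le C\log(2T/r)\Big(\eps\log^4(1/\eps)\,R+\frac{E}{\eps}\Big)+CT\log n.\]
\end{theorem}

\subsection{Outline}

\subsubsection{The LHPT and its cylinders}
We use Krikun's skeleton decomposition \cite{Kri} in the form given by Curien and Le~Gall \cite[Sections 2 and 3]{CL}, with the orientation and vocabulary of \cite{MRY}. Let
\[\theta(k)=\frac{3\binom{2k}{k}}{2\cdot4^k(k+1)(k+2)},\qquad k\ge0.\]
This is a probability distribution of mean $1$, and $\theta(k)$ is of order $k^{-5/2}$.

The \emph{lower half-plane triangulation} (LHPT) $\CL$ contains a bi-infinite path $\{t\}\times\Z$ for each integer $t\ge0$. The vertex $(t,j)$ has \emph{time} $t$ and \emph{height} $j$. The edges of the path at time $t$ form generation $t$ of a two-sided sequence of independent Galton--Watson trees with offspring law $\theta$. Suppose that the children of the edge from $(t,j)$ to $(t,j+1)$ are the $k$ edges between $(t+1,i)$ and $(t+1,i+k)$. Then this edge spans a triangle with apex $(t+1,i+k)$. Below the triangle lies its \emph{slot}, a $(k+2)$-gon with vertices $(t,j),(t+1,i),\dots,(t+1,i+k)$. The slots are filled with independent Boltzmann triangulations.

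The lower side of the slot leads from $(t,j)$ to $(t+1,i)$. Following such sides gives the \emph{bottom-most geodesic} from $(t,j)$. It is a geodesic because a path between times $s$ and $t$ has length at least $|t-s|$. Heights are normalized so that the one from the origin stays at height $0$. The region between the bottom-most geodesics from $(t,j)$ and $(t,j+p)$ is the \emph{bubble} of initial height $p$ started at $(t,j)$. Its height evolves as a Galton--Watson process started from $p$. We write $\CL_{[s,t]}$ for the strip between times $s$ and $t$. The LHPT has a Markov property: seen from a vertex $(t,j)$ determined by $\CL_{[0,t]}$, the map $\CL_{[t,\infty)}$ is an LHPT independent of $\CL_{[0,t]}$.

Gluing the two sides of the bubble of initial height $p$ started at the origin produces a \emph{cylinder} $\CC$, whose law we denote by $\p_p$. The glued geodesic is the \emph{seam}, and its starting point $o$ is marked. As long as the population $X_t$ is positive, the edges at time $t$ form a simple cycle $\partial_t$ of length $X_t$. Statements about $\partial_t$ or $\CC_{[0,t]}$ refer to the event $\{X_t>0\}$. Given $\CC_{[0,t]}$, the rest of the cylinder has law $\p_{X_t}$, and this law is invariant under rotation.

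\subsubsection{Near-geodesics}
The distances from a marked vertex to the boundary of a Boltzmann map form a random walk bridge \cite{BG}. From this we deduce that a path with excess $\Delta$ can separate from a geodesic for time $h$ only with probability $O(\Delta/h)$. A first moment bound for chains of such separations gives Theorem~\ref{thm:stab}.

Confluence of exact geodesics in the Brownian map is studied in \cite{AKM,MQ}. The use of a Brownian profile to control nearly optimal paths is familiar in last passage percolation \cite{CHH,GH}. We do not use results from these papers.

\subsubsection{The embedding}
There are $K\approx\log n$ dyadic scales. In Rao's embedding each edge pays once at every scale, and the payments add in squares. We fix an ordered list of geodesics, and at scale $r$ we assign to each vertex the first geodesic within distance $r$. An edge pays only when this assignment changes, and at about $\sqrt K$ further fixed scales. By Theorem~\ref{thm:stab}, an average edge of any efficient path pays about $\sqrt K$ times. Exceptional edges may pay far more often. We therefore discount each successive payment by a factor of about $1-K^{-1/2}$, and show that the discounts shrink large distances by at most a factor of $2$. Every edge then pays about $\sqrt K$ in total, which gives distortion about $K^{1/4}$.

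The assignment rule is borrowed from the partitions of \cite{CKR,FRT}, with geodesics in place of centers. Periodic coordinates along a geodesic, cut off near earlier geodesics, were used by Abraham, Filtser, Gupta and Neiman \cite{AFGN}. Products of weights over scales are a standard tool in the study of conformal dimension; see \cite{CP}.

\subsubsection{The lower bound}
Here we keep the central ideas of \cite{MRY}. Long thin bubbles play the role of diamonds, and one tracks the greatest stretch of a geodesic segment over a class of locally constrained maps. Our change is to track the \emph{expected} stretch. Concentration then replaces the separate top and bottom explorations of \cite{MRY}, and bubbles of many sizes can be used at once.

\subsubsection{Organization}
Section~\ref{sec:skel} contains the estimates for the LHPT and for cylinders. Section~\ref{sec:sphere} relates cylinders to $\CT_n$ and bounds the volumes of balls. Theorem~\ref{thm:stab} is proved in Section~\ref{sec:stab}. The two halves of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}. The letters $c,C$ denote positive universal constants which may change from line to line. A set is \emph{$w$-separated} if its points are at mutual distance at least $w$.

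\section{Estimates for the skeleton}\label{sec:skel}

\subsection{The branching process}

The iterates of the generating function of $\theta$ are explicit (see \cite{CL} or \cite[Lemma 2.1]{MRY}):
\begin{equation}\label{eq:gf}
\E_1(z^{X_t})=1-\big(t+(1-z)^{-1/2}\big)^{-2},\qquad 0\le z<1.
\end{equation}

\begin{lemma}\label{lem:gw}
Let $p,t\ge1$ be integers and let $w\ge1$.
\begin{enumerate}[(i)]
\item $\p_1(X_t>0)=(t+1)^{-2}$. Hence $\p_p(X_t>0)\le p/t^2$, and $\p_p(X_t=0)\ge1/e$ if $p\le t^2$.
\item $\p_p(0<X_t\le w)\le6p\sqrt w\,(t+1)^{-3}$.
\item $\p_p(X_t\le w)\le2\exp\big(-p/(t+\sqrt{2w})^2\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $z=0$ in \eqref{eq:gf}. For the rest take $z=1-1/(2w)$, so that $z^w\ge1/2$. Markov's inequality gives (iii). Also
\[\E_1(z^{X_t};X_t>0)=(t+1)^{-2}-(t+\sqrt{2w})^{-2}\le2\sqrt{2w}\,(t+1)^{-3}.\]
This gives (ii) for $p=1$, and a union bound over the trees gives the general case.
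\end{proof}

The next construction is that of \cite[Section 2]{MRY}.

\begin{lemma}\label{lem:vertical}
Consider at most $\Delta^2$ consecutive edges at time $s$, and let $J$ be the number of them with descendants at time $s+\Delta$. Any two of their endpoints are joined, between times $s$ and $s+\Delta$, by a path of length at most $3(J+1)\Delta$. Moreover $\E(e^J)\le e^2$.
\end{lemma}

\begin{proof}
Removing the $J$ edges leaves $J+1$ intervals. Within each, all bottom-most geodesics merge by time $s+\Delta$. This gives a path of length at most $2\Delta(J+1)+J$. The variable $J$ is binomial with mean at most $1$.
\end{proof}

\subsection{Enumeration}

Set $g=(12\sqrt3)^{-1/2}$. Let $\T_{i,q}$ be the set of rooted triangulations of a simple $q$-gon with $i$ inner vertices. These have $2i+q-2$ triangles, and $\T_{0,2}$ consists of a single edge. Let $Z(q)=\sum_ig^{2i}\#\T_{i,q}$. The Boltzmann law gives mass $g^{2i}/Z(q)$ to each element of $\T_{i,q}$. From \cite[Section 2]{CL} we have
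\begin{equation}\label{eq:enum}
\#\T_{i,1}\sim Cg^{-2i}i^{-5/2},\qquad Z(1)=\frac{2-\sqrt3}{4},\qquad Z(k+2)=\sqrt3\,12^k\theta(k).
\end{equation}
The marked map $\CC_{[0,t]}$ determines its forest and the fillings of its slots \cite[Section 2.2]{CL}. By \eqref{eq:enum}, an edge has $k$ children and a given filling with $i$ inner vertices with probability $12^{1-k}g^{2(i+1)}$. So if $\mathfrak C$ is a possible value of $\CC_{[0,t]}$ with $q$ vertices on $\partial_t$ and $N$ other vertices, then
\begin{equation}\label{eq:weight}
\p_p(\CC_{[0,t]}=\mathfrak C)=12^{p-q}g^{2N}.
\end{equation}

A \emph{general disk} is a planar map with an outer face, whose boundary need not be simple, and all of whose other faces are triangles. Its \emph{perimeter} is the degree of the outer face, and its \emph{weight} is $g^{\#\text{triangles}}$. It is rooted by choosing an outer corner. Put
\[\sR=\sqrt3,\qquad\sS=\frac{3-\sqrt3}{6g},\qquad\sigma=\sS+2\sqrt{\sR}=6g(1+\sqrt3).\]
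Then $(\sR,\sS)$ is the only non-negative solution of $\sR=1+2g\sR\sS$, $\sS=g(\sS^2+2\sR)$. Let $(Y_i)$ be the random walk from $0$ whose steps are $1,0,-1$ with probabilities $\sqrt{\sR}/\sigma$, $\sS/\sigma$, $\sqrt{\sR}/\sigma$.

We need two consequences of the bijection between pointed maps and labeled mobiles \cite{BDG}, under which labels are distances to the marked vertex. See \cite[Sections 2, 3 and 6]{BG}, and also \cite[Section 2]{Gui} for the recursion.

\begin{enumerate}
\item[(M1)] Consider rooted general disks of perimeter $\ell$ with a marked vertex. Prescribe the increments of the distance to the marked vertex around the boundary, as a sequence in $\{-1,0,1\}^\ell$ with sum $0$. The total weight of such disks is $\sR^{\#\{\text{steps }-1\}}\sS^{\#\{\text{steps }0\}}$. This equals $\sigma^\ell$ times the probability that $Y$ begins with these steps.
\item[(M2)] Give a mobile weight $g$ per triangle and $z_\ell\ge0$ per vertex of label $\ell\ge1$. The generating functions of rooted mobiles and half-mobiles with root label $\ell$ are the least non-negative solution of
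\begin{equation}\label{eq:RS}
\begin{aligned}
R_\ell&=z_\ell+gR_\ell(S_{\ell-1}+S_\ell)&&(\ell\ge1),\\
S_\ell&=g(S_\ell^2+R_\ell+R_{\ell+1})&&(\ell\ge0),
\end{aligned}
\end{equation}
with $R_0=0$. Moreover $R_1-z_1$ is the sum of $g^{\#\text{faces}}\prod_{v\ne y}z_{d(v,y)}$ over rooted triangulations of the sphere whose root edge is not a loop, where $y$ is the root vertex.
\end{enumerate}

\begin{lemma}\label{lem:critical}
Let $W(x)$ be the sum of $\text{weight}\times x^{\text{perimeter}}$ over rooted general disks, including the single vertex. Then $W(1/\sigma)=\sigma/(12g)$.
\end{lemma}

\begin{proof}
A rooted general disk other than the single vertex consists of an element of some $\T_{i,q}$ with a rooted general disk attached at each boundary vertex. Hence $xW(x)$ is the least non-negative fixed point of $u\mapsto x\widehat W(u)$, where $\widehat W(u)=1+\sum_{q\ge1}Z(q)g^{q-2}u^q$. Let $u_*=1/(12g)$. Since $\theta$ has mass $1$ and mean $1$, \eqref{eq:enum} gives
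\[\widehat W(u_*)=\frac{1+\sqrt3}{2}=\sigma u_*,\qquad u_*\widehat W'(u_*)=\frac{\sqrt3}{2}<\sigma u_*.\]
So for $x=1/\sigma$ the point $u_*$ is a fixed point with derivative less than $1$. By convexity it is the least one.
\end{proof}

\subsection{Endpoints of near-geodesics}

\begin{lemma}[Near-minima of a bridge]\label{lem:bridge}
Let $a\ge1$, $w>0$ and $j\ge2$. Let $A_\ell$ be the event that $Y_\ell=0$ and that $\{i\in\Z/\ell\Z:Y_i\le a+\min_{[0,\ell]}Y\}$ contains $j$ points which are $w$-separated in the cyclic distance. Then $\p(A_\ell)\le C\beta\ell^{-1/2}$, where one may take $\beta=a/\sqrt w$ if $j=2$, and $\beta=e^{-cj}$ if $w=a^2$.
\end{lemma}

\begin{proof}
\step{1}{The conditioned walk} Start the walk from $i\ge0$. By the hitting time theorem and the local limit theorem, it stays non-negative for $k$ steps and ends at $0$ with probability at most $C(i+1)k^{-3/2}$. Summing over $k$, it stays non-negative for $k$ steps with probability at most $C(i+1)k^{-1/2}$.

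Let $\mathbf Q_i$ be the Doob transform, by the harmonic function $x\mapsto x+1$, of the walk killed at $-1$. Under $\mathbf Q_i$ the process $1/(Y_k+1)$ is a supermartingale, with mean at most $Ck^{-1/2}$ at time $k$. By the maximal inequality,
\begin{equation}\label{eq:return}
\mathbf Q_i(Y_k\le a\text{ for some }k\ge u)\le Ca/\sqrt u\qquad(i\ge0,\ u>0).
\end{equation}
This is at most $1/2$ when $u$ is a large constant times $a^2$. By the strong Markov property, $\{k:Y_k\le a\}$ therefore contains at least $j/2$ points which are $a^2$-separated with $\mathbf Q_0$-probability at most $Ce^{-cj}$.

\step{2}{Cyclic shifts} Some cyclic shift of any bridge is non-negative, so $\p(A_\ell)\le\ell\,\p(A_\ell,\min_{[0,\ell]}Y=0)$. For an event $F$ of the first $\lfloor\ell/2\rfloor$ steps, Step~1 gives
\[\p\big(F,\ \min\nolimits_{[0,\ell]}Y=0,\ Y_\ell=0\big)\le C\ell^{-3/2}\,\mathbf Q_0(F).\]
The same holds for the reversed path. Of two $w$-separated points, one is at cyclic distance at least $w/2$ from $0$. Of $j$ points, at least $j/2$ lie in one half of the path. Both claims now follow from Step~1.
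\end{proof}

In the LHPT, let $N_t(a)$ be the set of heights $i$ such that $(t,i)$ is joined to the origin by a path in $\CL_{[0,t]}$ of length at most $t+a$. In a cylinder, for $I\subseteq\partial_s$ and $t>s$, let $N_t(I,a)$ be the set of vertices of $\partial_t$ joined to $I$ by a path in $\CC_{[s,t]}$ of length at most $t-s+a$.

\begin{proposition}\label{prop:endpoints}
For all $t\ge1$, $a\ge1$, $w>0$ and $j\ge1$,
\begin{align*}
\p\big(N_t(a)\not\subseteq(-w,w)\big)&\le Ca/\sqrt w,\\
\p\big(N_t(a)\text{ has an $a^2$-separated subset of size }j\big)&\le Ce^{-cj}.
\end{align*}
\end{proposition}

\begin{proof}
Let $j,w,\beta$ be as in either case of Lemma~\ref{lem:bridge}. Since $0\in N_t(a)$, it suffices to show that $N_t(a)$ has a $w$-separated subset of size $j$ with probability at most $C\beta$. Fix a large integer $P$. Let $F_s$ be the event that $X_s\ge P$ and that $N_s(o,a)$ contains $j$ vertices which are $w$-separated along $\partial_s$.

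\step{1}{From cylinders to disks} Work under $\p_1$, on $\{X_s>0\}$ with $s\ge1$. Fill the loop $\partial_0$ with a single triangle, which adds a vertex $x$ of degree one adjacent to $o$. At each vertex of $\partial_s$ attach to $\CC_{[0,s]}$ an independent rooted general disk, with law proportional to $\text{weight}\times\sigma^{-\text{perimeter}}$. The result is a general disk with marked vertex $x$.

This disk determines $s$, the cylinder and the attached disks. Indeed, the filled cylinder consists of the triangles reachable from $x$ by crossing inner edges, and $s+1$ is the distance from $x$ to the boundary. In the notation of \eqref{eq:weight}, the filled cylinder has $2N+q$ triangles. By \eqref{eq:weight} and Lemma~\ref{lem:critical}, an outcome with $f$ triangles and perimeter $\ell$ has probability
\[12\,(12g)^{-q}g^f\sigma^{-(\ell-q)}(12g/\sigma)^q=12g^f\sigma^{-\ell}.\]
It has $\ell$ distinct rootings, because a marked vertex of degree one rules out symmetries.

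On $F_s$ we have $\ell\ge P$. The vertices of $N_s(o,a)$ are within $a$ of minimizing the distance from $x$ to the boundary, and attaching disks only increases their separation along it. So (M1) and Lemma~\ref{lem:bridge} give
\begin{equation}\label{eq:sumF}
\sum_{s\ge1}\p_1(F_s)\le\sum_{\ell\ge P}\frac{12}{\ell}\,\p(A_\ell)\le C\beta P^{-1/2}.
\end{equation}

\step{2}{Restarting on the seam} If $o_s$ is the vertex of the seam at time $s$, then $N_{s+t}(o_s,a)\subseteq N_{s+t}(o,a)$. The Markov property gives
\[\p_1(F_{s+t})\ge\p_1(X_s>2P)\inf_{p>2P}\p_p(F_t).\]
By Lemma~\ref{lem:gw}(i) and (ii), $\p_1(X_s>2P)\ge\frac12(s+1)^{-2}$ for $s\ge C\sqrt P$. Summing over $s$ and comparing with \eqref{eq:sumF}, we get $\inf_{p>2P}\p_p(F_t)\le C\beta$.

\step{3}{Letting $P\to\infty$} Build the cylinder of law $\p_p$ from the $p$ trees of $\CL$ nearest to the origin, with $o$ at the origin. Any finite family of paths of $\CL_{[0,t]}$ lies in this cylinder for large $p$, and $X_t/p\to1$ almost surely. So if $N_t(a)$ has a $w$-separated subset of size $j$, then for all large $p$ the same is true of $N_t(o,a)$, and $X_t\ge p/2$. Fatou's lemma and Step~2 finish the proof.
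\end{proof}

\begin{corollary}\label{cor:cyl}
Let $p,t,a,j\ge1$ and $w>0$. Under $\p_p$, the set $N_t(o,a)$ lies within distance $w$ of the seam along $\partial_t$, except with probability $Ca/\sqrt w$. It is covered by $2j$ arcs of at most $2a^2+1$ vertices each, except with probability $Ce^{-cj}$.
\end{corollary}

\begin{proof}
Given a path from $o$, replace its part before the last visit to the seam by the seam itself. The length does not increase. After cutting along the seam, we obtain a path of $\CL_{[0,t]}$ from $(0,0)$ or from $(0,p)$. Apply Proposition~\ref{prop:endpoints} at these two vertices.
\end{proof}

\section{From cylinders to the sphere}\label{sec:sphere}

\subsection{Comparison of laws}

Let $x,y$ be vertices of $\CT_n$ with $d(x,y)=H+1\ge2$. Root the map at an edge leaving $y$. Doubling this edge and inserting a loop at $y$ is a bijection from rooted triangulations onto $\T_{n-1,1}$, and it preserves distances \cite[Section 2.1]{CL}. Take the triangles incident to a vertex at distance less than $H$ from $y$, and add the complementary components not containing $x$ (other than the $1$-gon). By \cite[Section 2]{CL}, this hull has a skeleton decomposition. After marking a vertex on its outer cycle, it is a possible value of $\CC_{[0,H]}$ with $X_H=1$. We denote it by $\CC^{x,y}$. Every path from $x$ to $y$ meets each of its cycles $\partial_t$, and the vertices of $\partial_t$ are at distance $H-t$ from $y$.

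The bounds below hold simultaneously for all choices of the root edge and the marked vertex.

\begin{lemma}\label{lem:transfer}
For any set $\mathcal A$ of marked cylinders,
\[\p(\CC^{x,y}\in\mathcal A\text{ for some }x,y)\le Cn^6\max_{p,H\le n}\p_p(X_H>0,\ \CC_{[0,H]}\in\mathcal A).\]
\end{lemma}

\begin{proof}
First use the actual root edge of $\CT_n$. Let $\mathfrak C$ have $X_0=p$, $X_H=1$, and $N$ vertices off $\partial_H$. A triangulation in which $\mathfrak C$ occurs as a hull is obtained by gluing an element of $\T_{n-1-N,p}$ to $\partial_0$. By \eqref{eq:enum} and \eqref{eq:weight}, this has probability at most
\[\frac{g^{-2(n-1-N)}Z(p)}{\#\T_{n-1,1}}\le Cn^{5/2}12^pg^{2N}\le Cn^{5/2}\,\p_p(\CC_{[0,H]}=\mathfrak C).\]
Sum over $\mathfrak C\in\mathcal A$ and $p,H\le n$. Since $\CT_n$ is invariant under uniform re-rooting, allowing all root edges costs a factor of at most $6n$.
\end{proof}

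\begin{lemma}[Likely patterns occur everywhere]\label{lem:pattern}
For each $\kappa>0$ there is $C_\kappa$ with the following property. Let $a\ge1$ be an integer. Let $\CW$ be an event of probability at least $\kappa$ for the first $a$ time steps of a bubble of initial height $a^2$. With probability $1-O(n^{-2})$, uniformly in $a$ and $\CW$, every strip of duration at least $C_\kappa a\log n$ in every $\CC^{x,y}$ contains such a piece of a bubble for which $\CW$ occurs.
\end{lemma}

\begin{proof}
Under $\p_p$, condition on $\CC_{[0,s]}$. If $X_s\le a^2$, the population dies by time $s+a$ with probability at least $1/e$. Otherwise the $a^2$ trees next to the seam realize $\CW$ with probability at least $\kappa$. So the probability of surviving $k$ consecutive periods of length $a$ without realizing $\CW$ is at most $(1-\min(\kappa,1/e))^k$. Take a union bound over the starting time and apply Lemma~\ref{lem:transfer}.
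\end{proof}

\subsection{Volumes of balls}

Let $B(y,r)$ be the set of vertices within distance $r$ of $y$.

\begin{proposition}\label{prop:volume}
With high probability, for all $y\in\CT_n$ and $1\le r\le\diam(\CT_n)$,
\[cr^4(\log n)^{-4}\le\#B(y,r)\le Cr^4\log n.\]
In particular $\diam(\CT_n)\ge c(n/\log n)^{1/4}$.
\end{proposition}

\begin{proof}
\step{1}{The upper bound} For $z_\ell\equiv1$, the two equations in \eqref{eq:RS} are solved by the constants $(\sR,\sS)$. By direct substitution they are also solved by
\[\bar R_\ell=\sR-\frac{\sR}{(\ell+1)^2},\qquad\bar S_\ell=\sS-\frac{6g}{(\ell+1)(\ell+2)},\]
which are non-negative. Consider the average of these two solutions. We have
\[\frac{u+\bar u}2\cdot\frac{v+\bar v}2=\frac{uv+\bar u\bar v}2-\frac{(u-\bar u)(v-\bar v)}4.\]
Hence the average satisfies the second equation with $\ge$ in place of $=$, and it satisfies the first equation with
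\[z_\ell=1+\frac g4\cdot\frac{\sR}{(\ell+1)^2}\cdot\frac{12g}{\ell(\ell+2)}=1+\frac1{4\ell(\ell+1)^2(\ell+2)}.\]
It therefore dominates the least solution for these weights, so $R_1\le\sR$. Every vertex is incident to an edge which is not a loop. Thus (M2), \eqref{eq:enum} and re-rooting give
\[\E\Big(\sum_y\prod_{v\ne y}z_{d(v,y)}\Big)\le Cn^{7/2}.\]
With high probability all these products are at most $n^4$. Since $\log z_\ell\ge cr^{-4}$ for $\ell\le r$, the upper bound follows.

\step{2}{A large slot} Start from $a^2$ individuals, with $a$ large. Taking $z=1-a^{-2}$ in \eqref{eq:gf} gives, for $s<a$,
\[\E\min(1,X_s/a^2)\ge1-\E(z^{X_s})\ge1-e^{-1/4}>1/5.\]
So with probability at least $1/10$, generations $0,\dots,a-1$ contain at least $a^3/10$ individuals. Let $q$ be the probability that some individual in these generations has between $a^2$ and $2a^2$ children. Reveal offspring numbers in breadth-first order. Each lies in this range with conditional probability at least $ca^{-3}$. Hence $q\ge c(1/10-q)$, and $q$ is bounded below.

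By \cite{AHS}, the Boltzmann Type~I triangulation of a $k$-gon converges in the Gromov--Hausdorff--Prokhorov sense to the free Brownian disk, when distances and the counting measure are scaled by constant multiples of $k^{-1/2}$ and $k^{-2}$. In particular, for large $k$, with probability at least $1/2$ it has at least $ck^2$ inner vertices and diameter at most $C\sqrt k$. So the following event $\CW$ has probability bounded below: some slot before time $a$ has at least $ca^4$ inner vertices and diameter at most $Ca$.

\step{3}{The lower bound} Apply Lemma~\ref{lem:pattern} to $\CW$ for all $a_0\le a\le n$, where $a_0$ is a large constant. Given $y$ and $r$, put $a=\lfloor r/(C'\log n)\rfloor$ with $C'$ large. If $a<a_0$ the bound is trivial. Otherwise choose $x$ with $d(x,y)\ge r/2$. The last $\lfloor r/4\rfloor$ time steps of $\CC^{x,y}$ contain a slot as above, and this slot lies in $B(y,r)$.
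\end{proof}

\section{Stability of geodesics}\label{sec:stab}

\subsection{Links between cells}

Fix integers $1\le\Delta\le h/2$ and put $\eps=\Delta/h$. Starting at the seam, cut each cycle $\partial_t$ into \emph{cells} of $\Delta^2$ consecutive vertices, the last cell being possibly smaller. Let $I\subseteq\partial_t$ and $I'\subseteq\partial_{t'}$ be cells with $t'\ge t+2h$. For an integer $k\ge1$, write $I\to_kI'$ if both of the following hold.
\begin{enumerate}[(a)]
\item The cell $I'$ meets $N_{t'}(I,k\Delta)$.
\item Either $k\Delta\ge h$, or the bottom-most geodesics from the vertices of $N_{t'-h}(I,k\Delta)$ have not all merged by time $t'$.
\end{enumerate}

\begin{lemma}\label{lem:link}
For every $p$, every $t'\ge t+2h$ and every cell $I\subseteq\partial_t$,
\[\E_p\Big(\sum_{k\ge1}e^{2-k}\,\#\{I'\subseteq\partial_{t'}:I\to_kI'\}\;\Big|\;\CC_{[0,t]}\Big)\le\lambda:=C\eps\log^4(1/\eps).\]
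\end{lemma}

\begin{proof}
The argument does not depend on where the partition of $\partial_{t'}$ starts. So we may assume that $t=0$ and $o\in I$. By Lemma~\ref{lem:vertical}, except with probability $Ce^{-j}$,
\begin{equation}\label{eq:topoint}
N_s(I,k\Delta)\subseteq N_s(o,(k+3j)\Delta)\qquad\text{for all }s\ge\Delta.
\end{equation}
Let $U$ be the number of cells satisfying (a). By \eqref{eq:topoint} and Corollary~\ref{cor:cyl},
\begin{equation}\label{eq:Utail}
\p(U>Ck^2j^3)\le Ce^{-cj}\qquad(j\ge1).
\end{equation}

For $a\ge1$, let $D$ be the greatest distance along $\partial_{t'-h}$ from the seam to a vertex of $N_{t'-h}(o,a)$. It is determined by $\CC_{[0,t'-h]}$. The geodesics from this set all merge by time $t'$ unless one of at most $2D$ trees survives $h$ generations. By Lemma~\ref{lem:gw}(i) and Corollary~\ref{cor:cyl}, this has probability at most
\[\E\min(1,2D/h^2)\le\int_0^1\frac{Ca}{h\sqrt u}\,du\le\frac{Ca}h.\]
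Now take $j=\lceil C'\log(1/\eps)\rceil$ with $C'$ large, and $a=(k+3j)\Delta$. By \eqref{eq:topoint}, the event $F$ in (b) has probability at most $Ckj\eps$; this is trivial if $k\Delta\ge h$. By \eqref{eq:Utail},
\[\E(U\one_F)\le Ck^2j^3\,\p(F)+\E(U;U>Ck^2j^3)\le Ck^3j^4\eps.\]
Multiply by $e^{2-k}$ and sum over $k$.
\end{proof}

\subsection{Split levels}

Fix $x,y\in\CT_n$ with $d(x,y)=R=H+1\ge2$, and consider $\CC^{x,y}$. The \emph{level} of a vertex $v$ of $\CT_n$ is $H-d(v,y)$. Thus $x$ has level $-1$ and $\partial_t$ has level $t$. Give each $v\ne y$ a successor of the next level. If $v$ lies on a cycle $\partial_t$, this is the next vertex of its bottom-most geodesic. Otherwise it is any neighbor closer to $y$. Following successors gives the \emph{ray} from $v$, which is a geodesic to $y$.

Let $\gamma$ be a path from $x$ to $y$ with excess $E$. It has $R+E+1$ indices and visits each of the $R+1$ levels $-1,\dots,H$. So at most $E$ of these levels are visited more than once, and for every set $A$ of integers,
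\begin{equation}\label{eq:levels}
\#\{i:d(\gamma_i,y)\in A\}\le\#A+E.
\end{equation}
If a level $t\ge0$ is visited only once, the visit takes place on $\partial_t$. The path has lower levels before this visit and higher levels after it. Between two such levels $t<t'$, it therefore stays in the strip $\CC^{x,y}_{[t,t']}$.

\begin{definition}
A level $t\in[0,H]$ is \emph{$h$-split} for $\gamma$ if $\gamma$ visits it only once, and the rays from the vertices of $\gamma$ with levels in $[t-4h,t-2h]$ do not all pass through the same vertex at level $t$.
\end{definition}

\begin{proposition}\label{prop:split}
With high probability the following holds for all $x,y$ and all integers $1\le\Delta\le h/2\le n$, with $\eps=\Delta/h$. For every path from $x$ to $y$ with excess $E$, the number of $h$-split levels is at most
\[C\eps\log^4(1/\eps)R+5E/\eps+Ch\log n.\]
\end{proposition}

\begin{proof}
\step{1}{Counting chains} A \emph{chain} is a sequence of cells $I_0\to_{k_1}I_1\to_{k_2}\cdots\to_{k_A}I_A$, with $A\ge0$, whose times $t_0<\dots<t_A\le H$ are congruent modulo $5h$. Give it weight $\prod_ie^{2-k_i}$, and let $\Sigma$ be the total weight of all chains. There are at most $X_{t_0}$ choices of $I_0$. Applying Lemma~\ref{lem:link} successively and summing over the possible sets of times,
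\[\E_p(\Sigma)\le(H+1)\,p\,(1+\lambda)^{H/(5h)}.\]
Apply Markov's inequality, a union bound over $\Delta$ and $h$, and Lemma~\ref{lem:transfer}. With high probability, for all $x,y,\Delta,h$, the cylinder $\CC^{x,y}$ satisfies
\begin{equation}\label{eq:Sigma}
\log\Sigma\le\lambda H/(5h)+12\log n.
\end{equation}

\step{2}{A path yields a chain} Let $t_0<\dots<t_A$ be the $h$-split levels of $\gamma$ in one residue class modulo $5h$. Let $I_i$ be the cell in which $\gamma$ visits level $t_i$. Write the length of $\gamma$ between levels $t_{i-1}$ and $t_i$ as $t_i-t_{i-1}+E_i$. Then $E_i\ge0$ and $\sum_iE_i\le E$. Put $k_i=\lfloor E_i/\Delta\rfloor+1$. We claim that $I_{i-1}\to_{k_i}I_i$.

Condition (a) holds because this part of $\gamma$ stays in the strip. For (b), suppose that $k_i\Delta<h$. Let $u$ be a vertex of $\gamma$ with level in $[t_i-4h,t_i-2h]$. It lies between the visits to $t_{i-1}$ and $t_i$. Since $E_i<h$, the path does not reach level $t_i-h$ before $u$. Follow $\gamma$ up to $u$ and then follow the ray from $u$. This new path visits each of the levels $t_{i-1}$ and $t_i-h$ once, and its length between them exceeds their difference by at most $E_i$. So the ray from $u$ passes through $N_{t_i-h}(I_{i-1},k_i\Delta)$, and from there it is a bottom-most geodesic. As $t_i$ is split, (b) follows.

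\step{3}{Conclusion} This chain has weight at least $e^{A-E/\Delta}$. By \eqref{eq:Sigma}, $A\le E/\Delta+\lambda H/(5h)+12\log n$. Sum $A+1$ over the $5h$ residue classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
We may assume that $R\ge2$ and $T\le n$, since otherwise the bound exceeds the number of indices. Let $h_0\in(r/8,r/4]$ and $h_1\in[T,2T)$ be powers of two. Call a level $t\in[4h_1,H]$ \emph{regular} if each of $\gamma,\gamma'$ visits it once, and it is not $h$-split for either path for any power of two $h\in[h_0,h_1]$. Apply Proposition~\ref{prop:split} with $\Delta=\lfloor\eps h\rfloor\ge\eps h/2$. It shows that the number of levels in $[-1,H]$ which are not regular is at most the right-hand side in the theorem.

Let $t$ be regular. The intervals $[t-4h,t-2h]$ for successive values of $h$ share a level. So the rays from all vertices of $\gamma$ with levels in $[t-4h_1,t-2h_0]$ pass through a single vertex at level $t$. The same holds for $\gamma'$. This range has length at least $3T$, so it contains the level of a vertex common to both paths. Hence the two vertices at level $t$ coincide.

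It follows that every vertex of $\gamma$ at level $t-2h_0$ is within $4h_0\le r$ of $\gamma'$. So the number of indices with $d(\gamma_i,\gamma')\le r$ is at least the number of regular levels. Since $\gamma$ has at most $R+E+1$ indices, the theorem follows.
\end{proof}

\section{The upper bound on the distortion}\label{sec:upper}

This section is deterministic. We fix a planar graph with $n$ vertices, $n$ large, which satisfies the conclusions of Theorem~\ref{thm:stab} and Proposition~\ref{prop:volume}. Let $K$ be the power of two in $[\log_2n,2\log_2n)$. Planarity enters only through the following result.

\begin{lemma}[{\cite{KPR,Rao}}]\label{lem:rao}
Let $\rho$ be the shortest-path pseudometric of a finite connected planar graph with non-negative edge lengths, and let $r>0$. There is a map $\Psi$ into $\ell^2$, $1$-Lipschitz for $\rho$, such that $\|\Psi(x)-\Psi(y)\|\ge cr$ whenever $\rho(x,y)\ge r$.
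\end{lemma}

\subsection{An ordered list of geodesics}

For $0\le i\le K$, let $\CN_i$ be a maximal $2^i/K$-separated set of vertices. Let $\CP_i$ contain one geodesic for each pair of points of $\CN_i$, possibly equal, at distance at most $2^{i+1}$. List the members of $\CP_K$, then those of $\CP_{K-1}$, and so on, as $P_1,P_2,\dots$. Every vertex lies on one of them. Define
\[\pi(v,r)=\min\{k:d(v,P_k)\le r\},\qquad A_j=\{v:\pi(v,2^j)\ne\pi(v,2^{j+1})\}.\]
Note that $\pi(v,r)$ is non-increasing in $r$.

By Proposition~\ref{prop:volume}, a ball of radius $2^{i+3}$ contains at most $CK^9$ points of $\CN_i$. Consequently,
\begin{equation}\label{eq:few}
\text{a ball of radius $2^{i+2}$ meets at most $K^{20}$ members of }\CP_i\cup\dots\cup\CP_K.
\end{equation}

\begin{proposition}\label{prop:switch}
There is $\alpha=C(\log K)^3$ such that, if $2^j\ge K^{68}$, every path $\gamma$ with span $R$ and excess $E$ satisfies
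\[\#\{t:\gamma_t\in A_j\}\le\alpha\big(R/\sqrt K+E\sqrt K\big)+K^{68}2^j.\]
\end{proposition}

\begin{proof}
Put $r=2^j$ and $T=K^{66}r=2^i$. If $i>K$, then $T>n$ and the bound is trivial. So assume $i\le K$.

\step{1}{Two geodesics do not run side by side} Let $P,Q$ be geodesics, with $Q$ of length at most $2T$. Let $X=\{u\in Q:r/2<d(u,P)\le3r\}$. We claim that
\begin{equation}\label{eq:parallel}
\#X\le CK^{45}r.
\end{equation}
Cut $Q$ into at most $2K^{22}$ pieces of length at most $K^{44}r$. In each piece meeting $X$, let $u,u'$ be the first and last vertices of $X$. Replace the part between them by a shortest path from $u$ to $P$, a segment of $P$, and a shortest path from $P$ to $u'$. This adds at most $12r$ to the length. So the new path $Q'$ has excess at most $24K^{22}r$.

Every vertex of $Q'$ lies on $P$ or within $3r$ of a retained vertex of $Q$. Hence a vertex of $X$ at distance more than $4r$ from the points $u,u'$ of its piece is at distance more than $r/2$ from $Q'$. Apply Theorem~\ref{thm:stab} to $Q,Q'$ with $\eps=K^{-22}$, radius $r/2$ and piece length $K^{44}r$. This gives \eqref{eq:parallel}.

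\step{2}{The path follows listed geodesics} Cut $\gamma$ into $q\le(R+E)/T+1$ pieces of length at most $T$, with endpoints $v_0,\dots,v_q$. Choose $v_a'\in\CN_i$ within $T/K$ of $v_a$, and let $Q_a\in\CP_i$ join $v'_{a-1}$ to $v'_a$. Form $\gamma'$ by going, for each $a$ in turn, from $v_{a-1}$ to $v'_{a-1}$, then along $Q_a$, and then to $v_a$. Call the first and last of these three geodesics \emph{connectors}. The excess of $\gamma'$ is at most $E+4qT/K$.

Apply Theorem~\ref{thm:stab} with $\eps=K^{-1/2}(\log K)^{-2}$. The number of indices with $d(\gamma_t,\gamma')>r/4$ is at most
\begin{equation}\label{eq:far}
C(\log K)^3\big(R/\sqrt K+E\sqrt K\big)+CKT.
\end{equation}

\step{3}{The remaining indices} Let $y$ be the last vertex of $\gamma$. Let $v\in A_j$ be within $r/4$ of some $u\in\gamma'$. We count the possible values of $d(v,y)$. The case where $u$ is on a connector gives at most $CqT/K$ values.

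Suppose that $u\in Q_a$, and let $P=P_{\pi(v,2r)}$. It is listed no later than $Q_a$, so by \eqref{eq:few} there are at most $K^{20}$ choices of $P$ for each $a$. Since $v\in A_j$, we have $r<d(v,P)\le2r$. Hence every vertex of $Q_a$ within $r/4$ of $u$ belongs to the set $X$ defined by $Q_a$ and $P$. An $r$-separated set of such vertices $u$ therefore has at most $4\#X/r+1$ elements. So for fixed $a$ and $P$, the number of values of $d(v,y)$ is at most $C(\#X+r)\le CK^{45}r$.

In total there are at most $CqT/K$ values. By \eqref{eq:levels}, they account for at most $CqT/K+E$ indices. Adding \eqref{eq:far} completes the proof.
\end{proof}

\subsection{Discounted edge lengths}

Let $M=70\log_2K$, and let $m$ be a multiple of $M$ in $[\sqrt K,2\sqrt K]$. For $0\le j\le2K$, put
\[U_j=\{v:\pi(v,2^{j-8})\ne\pi(v,2^{j+8})\}.\]
An edge is \emph{$j$-active} if it has an endpoint in $U_j$, or if $m$ divides $j$. For edge lengths $w$, let $d_w$ denote the shortest-path distance.

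\begin{proposition}\label{prop:weights}
There are edge lengths $W_0,\dots,W_{2K}$ with values in $(0,1]$ such that, for all vertices $x,y$, all $j$ and every edge $e$,
\begin{gather}
d(x,y)\le2d_{W_j}(x,y)+2^{j-m-11},\label{eq:Wlower}\\
\sum_{j\,:\,e\text{ is $j$-active}}W_j(e)^2\le C\sqrt K(\log K)^4.\label{eq:budget}
\end{gather}
\end{proposition}

\begin{proof}
\step{1}{Definition} Let $b_j(e)$ be the indicator that $e$ has an endpoint in $U_j$, and let $\tau=1/(18\alpha\sqrt K)$. Set $w_j\equiv1$ for all integers $j<M$, and
\[w_j=(1-\tau b_j)\,w_{j-M}\quad(M\le j\le2K),\qquad W_j=w_{j-2m}.\]

\step{2}{Proof of \eqref{eq:budget}} There are $O(\sqrt K)$ indices with $j<M$ or $m\mid j$. In a fixed residue class modulo $M$, list the indices $j\ge M$ with $b_j(e)=1$ in increasing order. The $k$-th of them has $W_j(e)\le(1-\tau)^{(k-2m/M)_+}$. So the class contributes at most $2m/M+1/\tau$. The total is $O(\sqrt K+M/\tau)$, as required.

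\step{3}{Proof of \eqref{eq:Wlower}} Let $\kappa_j=(1-2/K)^{\lfloor j/M\rfloor}$, which is at least $1/2$ for $0\le j\le2K$. We prove by induction that
\begin{equation}\label{eq:induction}
d_{w_j}(x,y)\ge\kappa_j\,d(x,y)\qquad\text{whenever }d(x,y)\ge2^{j+M-11}.
\end{equation}
This implies \eqref{eq:Wlower} because $m\ge M$. It is clear for $j<M$.

Let $j\ge M$ and $\rho=2^{j-11}$, and take any path from $x$ to $y$. Put $u_0=x$, and let $u_{a+1}$ be the first vertex after $u_a$ at distance $\rho$ from $u_a$. Let $u_q$ be the last vertex so defined. By induction, each of the $q$ pieces has $w_{j-M}$-length at least $\kappa_{j-M}\rho$. Let $q'$ of them contain an edge with $b_j=1$. Then the path has $w_j$-length at least $\kappa_{j-M}(q\rho-\tau q'\rho)$.

Join consecutive points $u_a$ by geodesics. This gives a path of length $q\rho$ and span $R\ge d(x,y)-\rho$. The geodesics replacing the $q'$ pieces lie within $2\rho$ of $U_j$. Any vertex $v$ that close to $U_j$ has $\pi(v,2^{j-9})\ne\pi(v,2^{j+9})$, so it belongs to one of the $18$ sets $A_{j-9},\dots,A_{j+8}$. By Proposition~\ref{prop:switch} and the choice of $\tau$,
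\[\tau q'\rho\le R/K+(q\rho-R)+K^{68}2^{j+8}.\]
Since $d(x,y)\ge K^{70}2^{j-11}$, we obtain
\[q\rho-\tau q'\rho\ge(1-1/K)\,d(x,y)-\rho-K^{68}2^{j+8}\ge(1-2/K)\,d(x,y).\]
This proves \eqref{eq:induction}.
\end{proof}

\subsection{The embedding}

\begin{proof}[Proof of Theorem~\ref{thm:main}, upper bound]
\step{1}{Single-scale coordinates} For $0\le j\le2K$, let $\ell_j(e)=W_j(e)$ if $e$ is $j$-active, and $\ell_j(e)=0$ otherwise. Let $\Psi_j$ be given by Lemma~\ref{lem:rao} for $d_{\ell_j}$ and $r=2^{j-9}$.

\step{2}{Coordinates along geodesics} Let $s_k(v)$ be the distance from $v$ to the first vertex of $P_k$. Let $D_k(v)=d(v,P_1\cup\dots\cup P_{k-1})$, with $D_1=\infty$. For $0\le i\le2K$, put
\[\psi_{k,i}(v)=\Big(\min\big\{2^i-d(v,P_k),\ D_k(v)-2^i,\ 2^{i+4}-D_k(v)\big\}\Big)_+,\]
where the third entry is omitted if $m\mid i$. If $\psi_{k,i}(v)>0$, then $k=\pi(v,2^i)$. If also $m\nmid i$, then $\pi(v,2^{i+4})<k$, so $v\in U_i$. Thus for fixed $i$ the supports are disjoint, and every edge meeting one of them is $i$-active.

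The complex function
\[\phi_{k,i}=\psi_{k,i}\exp\big(\sqrt{-1}\,s_k/2^i\big)\]
is $2$-Lipschitz. Let $f$ be any of the four positive and negative parts of its real and imaginary parts. Define
\[\tilde f(v)=\min_u\big(f(u)+4d_{W_i}(u,v)\big).\]
Then $\tilde f$ is $4$-Lipschitz for $d_{W_i}$. By \eqref{eq:Wlower},
\begin{equation}\label{eq:approx}
\max(0,f-2^{i-m-10})\le\tilde f\le f.
\end{equation}
In particular $\tilde f$ vanishes outside the support of $\psi_{k,i}$.

Let $F$ be the direct sum of all the maps $\Psi_j$ and all the functions $\tilde f$.

\step{3}{The Lipschitz constant} Let $e=uv$ be an edge. For each $i$, at most eight of the functions $\tilde f$ are non-zero at $u$ or $v$, and none is unless $e$ is $i$-active. By \eqref{eq:budget},
\[\|F(u)-F(v)\|^2\le C\sum_j\ell_j(e)^2\le C\sqrt K(\log K)^4.\]
It remains to show that $\|F(x)-F(y)\|\ge c2^j$ when $2^j\le d(x,y)<2^{j+1}$.

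\step{4}{Pairs not separated by $\Psi_j$} If $d_{\ell_j}(x,y)\ge2^{j-9}$, then $\Psi_j$ suffices. Otherwise take a path from $x$ to $y$ of $\ell_j$-length less than $2^{j-9}$. By \eqref{eq:Wlower}, it contains an edge which is not $j$-active. Apply \eqref{eq:Wlower} to its parts before the first such edge and after the last. We find $x',y'\notin U_j$ within $2^{j-7}$ of $x,y$ respectively. Since $d(x',y')\le2^{j+2}$,
\[\pi(x',2^{j+8})\le\pi(y',2^{j-8})=\pi(y',2^{j+8})\le\pi(x',2^{j-8})=\pi(x',2^{j+8}).\]
Let $k$ be the common value. Then $x$ and $y$ are within $2^{j-6}$ of $P_k$, and $D_k(x)>2^{j+7}$. As $P_k$ is a geodesic,
\begin{equation}\label{eq:slope}
\tfrac{15}{16}\,2^j\le|s_k(x)-s_k(y)|\le2^{j+1}.
\end{equation}

\step{5}{Conclusion} Let $i\ge j+3$ be least such that $m\mid i$ or $D_k(x)\le2^{i+3}$. Then $i\le j+m+2\le2K$ and $D_k(x)>2^{i+2}$. Since $d(x,y)<2^{i-2}$, the function $\psi_{k,i}$ is at least $2^{i-1}$ at both $x$ and $y$. By \eqref{eq:slope},
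\[|\phi_{k,i}(x)-\phi_{k,i}(y)|\ge2^{i-1}\sin\big(|s_k(x)-s_k(y)|/2^i\big)\ge2^{j-2}.\]
So one of the four functions $f$ has $|f(x)-f(y)|\ge2^{j-4}$. The error in \eqref{eq:approx} is at most $2^{j-8}$, and hence $|\tilde f(x)-\tilde f(y)|\ge2^{j-5}$.

Thus $F$ has distortion at most $CK^{1/4}(\log K)^2$.
\end{proof}

\section{The lower bound on the distortion}\label{sec:lower}

\subsection{Good bubbles}

We return to the LHPT. In this section $M$ is a large integer, $\eps=16^{-M}$, and $\eta\in(0,1)$ is a small universal constant. Let $s\ge0$ and $r$ be integers such that $\Delta=\eps r$ is a positive integer. We write $\mathcal B(s,r)$ for the bubble of initial height $\Delta^2$ started at $(s,0)$.

\begin{definition}\label{def:good}
The bubble $\mathcal B(s,r)$ is \emph{good} if the following hold.
\begin{enumerate}[(i)]
\item Exactly one of its $\Delta^2$ trees survives until time $s+\Delta$.
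\item Its height is positive at time $s+3r$ and zero at time $s+4r$.
\item Its top and bottom vertices at time $s+2r$ are at distance at least $\eta r$ in $\CL$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
There are $\eta,c_0>0$ such that, for large $M$, each $\mathcal B(s,r)$ is good with probability at least $c_0\eps^2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gw}(i), conditions (i) and (ii) hold with probability at least
\[e^{-1}\Delta^2\big((3r+1)^{-2}-(4r+1)^{-2}\big)\ge c\eps^2.\]
By Lemma~\ref{lem:gw}(ii), the height at time $s+3r$ lies in $(0,\eta r^2]$ with probability at most $C\sqrt\eta\,\eps^2$.

Suppose that this height exceeds $\eta r^2$ and that (iii) fails. Start at $(s+r,0)$, follow the bottom geodesic, cross to the top geodesic at time $s+2r$, and follow that. We reach a height above $\eta r^2$ at time $s+3r$ by a path in $\CL_{[s+r,s+3r]}$ of length at most $2r+\eta r$. By Proposition~\ref{prop:endpoints}, such a path exists with probability at most $C\sqrt\eta$. Its existence is independent of the survival of the bubble until time $s+r$, which has probability at most $\eps^2$. Now choose $\eta$ small.
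\end{proof}

Let $b$ be a positive integer, let $m=b/\eps^2$, and let $D$ be a large integer constant. The \emph{candidates} are the bubbles $\mathcal B(s,r)$ such that $r=16^ib/\eps$ for some $0\le i<M$, $s$ is a multiple of $D\eps r$, and $s+4r\le m$. The \emph{interval} of a candidate is $(s,s+4r)$. Order the candidates by decreasing $r$, and then by increasing $s$. \emph{Keep} a good candidate if its interval meets that of no earlier good candidate. The kept intervals are disjoint. Let $\Theta$ be their total length.

\begin{lemma}\label{lem:disjoint}
For a suitable $D$ and all large $M$, we have $\E(\Theta)\ge cM\eps m$.
\end{lemma}

\begin{proof}
Fix a candidate $\mathcal B(s',r')$, and let $\mathcal B(s,r)$ be an earlier one whose interval meets its interval. Let $G'$ and $G$ be the events that they satisfy condition (ii). Each has probability at most $\eps^2$.

\step{1}{Equal scales} If $r=r'$, then $s'-s=kD\eps r<4r$ for some $k\ge1$. On $G$ the earlier bubble survives for time $\min(s'-s,3r)\ge\frac34(s'-s)$. This survival is independent of $G'$. Hence $\p(G\cap G')\le2\eps^2/(kD)^2$.

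\step{2}{Different scales} If $r\ge16r'$, we claim that $\p(G\cap G')\le\eps^4$. If $s'\ge s+r$, this holds because survival until time $s+r$ is independent of $G'$.

Otherwise $s''=s'+4r'$ lies in $(s,s+2r)$. Let $H_t$ be the height of the larger bubble at time $t$, and put $s_0=\max(s,s')$. On $G'$, the individuals at time $s_0$ which belong to the smaller bubble have no descendants at time $s''$. Given the past, the descendants of the other individuals are independent of $G'$. Therefore
\[\E(H_{s''}\one_{G'})\le\E(H_{s_0}\one_{G'})=(\eps r)^2\,\p(G').\]
The equality holds because $H_{s_0}$ is constant if $s\ge s'$, and is independent of $G'$ if $s<s'$. The event $G'$ is determined at time $s''$, while $G$ requires survival for at least $r$ more generations. So $\p(G\cap G')\le\E(H_{s''}\one_{G'})/r^2\le\eps^4$.

\step{3}{Conclusion} At each larger scale, at most $6/\eps$ intervals meet that of $\mathcal B(s',r')$. So this candidate is kept with probability at least
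\[c_0\eps^2-4\eps^2/D^2-6M\eps^3\ge c_0\eps^2/2,\]
provided $D$ and then $M$ are large. There are at least $m/(2D\eps r)$ candidates at each of the $M$ scales $r$, and each has an interval of length $4r$.
\end{proof}

\subsection{The expected stretch}

Put $L=\eta/(20\sqrt\eps)$. A \emph{segment} is a part of a bottom-most geodesic, from a vertex $u$ at time $s$ to a vertex $u'$ at time $s+\ell$. Its \emph{domain} is the set of vertices within distance $3\ell$ of $u$ in $\CL_{[s,s+\ell]}$. The following is a variant of the notion of admissibility in \cite[Section 4]{MRY}.

\begin{definition}\label{def:adm}
A map $f$ from the domain to $\ell^2$ is \emph{admissible} if the following hold.
\begin{enumerate}[(i)]
\item $\|f(z)-f(z')\|\le1$ whenever $z,z'$ are adjacent in $\CL_{[s,s+\ell]}$.
\item For all $z=(t,j)$ and $z'=(t',j')$ in the domain,
\[L\|f(z)-f(z')\|\ge\max\big\{|t-t'|,\ \min\{d^{\CL}(z,z'),\,t-s,\,s+\ell-t\}\big\}.\]
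\end{enumerate}
\end{definition}

The \emph{stretch} of the segment is the supremum of $\|f(u)-f(u')\|/\ell$ over admissible maps, and is $0$ if there are none. It lies in $\{0\}\cup[1/L,1]$.

The minimum in (ii) is unchanged if distance is measured inside the strip. So the stretch is determined by the strip, seen from $u$. By the Markov property, consecutive segments of length $\ell$ along the bottom-most geodesic from a fixed vertex have i.i.d.\ stretches. Let $\chi(\ell)$ be their mean. Note also that an admissible map restricts to an admissible map for any segment whose strip and domain are contained in the given ones.

\begin{proposition}\label{prop:decrease}
For large $M$ and every $\ell\ge1$, if $\chi(\ell)\ge1/(2L)$ then
\[\chi(\eps^{-9}\ell)\le\chi(\ell)-cM\eps^2.\]
\end{proposition}

\begin{proof}
Take $b=\eps^{-7}\ell$, so that $m=\eps^{-9}\ell$. Put $\mu=\chi(\ell)+\eps^3\le2$.

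\step{1}{Concentration} Consider the segment from $(0,0)$ to $(m,0)$. For each candidate $\mathcal B(s,r)$, consider also the segment of length $4r$ starting at $(s,(\eps r)^2)$. Cut all of these into \emph{blocks} of length $b$. There are at most $2M\eps^{-4}$ blocks, and each consists of $\eps^{-7}$ segments of length $\ell$. Let $G$ be the event that in every block the average stretch of these segments is at most $\mu$. By Hoeffding's inequality,
\[\p(G^c)\le2M\eps^{-4}e^{-2/\eps}\le\eps^3.\]

\step{2}{The gain from a good bubble} Suppose that $G$ holds, and let $f$ be admissible for the segment from $(0,0)$ to $(m,0)$. Let $\mathcal B(s,r)$ be a good candidate. By Lemma~\ref{lem:vertical}, its two starting vertices are joined in the strip by a path of length at most $6\eps r$. Hence the domains of the segments of length $\ell$ along its two sides lie in the domain of $f$. The same is true along the whole line of height $0$. So across each of these blocks, $f$ changes by at most $\mu b$.

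Let $z_1=(s,0)$ and $z_3=(s+4r,0)$. Let $z_2,z_4$ be the top and bottom vertices at time $s+2r$. Each side of the quadrilateral $f(z_1),\dots,f(z_4)$ has length at most $2\mu r+6\eps r$, and $\|f(z_2)-f(z_4)\|\ge\eta r/L$. In Hilbert space, the squared diagonals of a quadrilateral sum to at most the sum of its squared sides. Thus
\[\|f(z_1)-f(z_3)\|^2\le(4\mu r+12\eps r)^2-400\eps r^2.\]
Since $4\mu+12\eps\le10$, it follows that
\[\|f(z_1)-f(z_3)\|\le4\mu r+12\eps r-20\eps r=(\mu-2\eps)\,4r.\]

\step{3}{Averaging} Use this bound on the kept intervals, and the bound $\mu b$ on the remaining blocks at height $0$. On $G$, the stretch of the long segment is at most $\mu-2\eps\Theta/m$. This also holds if there is no admissible map, because $\mu-2\eps\Theta/m\ge1/(2L)-2\eps\ge0$. On $G^c$ the stretch is at most $1$. By Lemma~\ref{lem:disjoint},
\[\chi(m)\le\mu-2\eps\,\E(\Theta)/m+\p(G^c)\le\chi(\ell)+2\eps^3-cM\eps^2.\qedhere\]
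\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, lower bound]
\step{1}{A segment with no admissible map} Iterate Proposition~\ref{prop:decrease} from $\ell=1$. After at most $1+C/(M\eps^2)$ steps, $\chi$ falls below $1/(2L)$. Each step multiplies the length by $16^{9M}$. So there is $m\le\exp(C\eps^{-2})$ with $\chi(m)<1/(2L)$. A non-zero stretch is at least $1/L$. Hence, with probability at least $1/2$, the segment from $(0,0)$ to $(m,0)$ has no admissible map.

\step{2}{Localization} Let $\Omega$ be the ball of radius $4m$ about the origin in $\CL_{[0,m]}$. Let $a=2C_1m$, where $C_1$ is an integer. If $\Omega$ meets the bottom-most geodesic from $(0,a^2/2)$ or from $(0,-a^2/2)$, then the height of that geodesic at time $m$ belongs to $N_m(4m)$.

By Proposition~\ref{prop:endpoints}, we can choose $w=Cm^2$ so that $N_m(4m)\subseteq(-w,w)$ with probability at least $7/8$. By Lemma~\ref{lem:gw}(iii), if $C_1$ is a large constant, both heights exceed $w$ in absolute value with probability at least $7/8$.

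Let $\CW$ be the event that $\Omega$ avoids both geodesics and that there is no admissible map. Then $\p(\CW)\ge1/4$. Moreover $\CW$ is determined by the first $a$ time steps of the bubble of initial height $a^2$ between these geodesics.

\step{3}{Transfer to the sphere} Choose $M$ as large as possible subject to $2C_1\exp(C\eps^{-2})\le n^{1/5}$, with $C$ as in Step~1. Then $a\le n^{1/5}$ and $L\ge c(\log n)^{1/4}$. By Proposition~\ref{prop:volume} and Lemma~\ref{lem:pattern}, with high probability some $\CC^{x,y}$ contains a piece of a bubble for which $\CW$ occurs.

Suppose that $F\colon\CT_n\to\ell^2$ satisfies $d(u,v)/L\le\|F(u)-F(v)\|\le d(u,v)$ for all $u,v$. Restrict it to the copy of the domain of the segment. Condition (i) of Definition~\ref{def:adm} clearly holds. For (ii), note first that $d(z,z')\ge|t-t'|$ in $\CT_n$. Next, the vertices of $\Omega$ which are not on the lines at times $0$ and $m$ are interior to the bubble, so they have no further neighbors in $\CT_n$. A path of $\CT_n$ from $z$ of length less than $\min(t,m-t)$ therefore stays in $\Omega$, and is a path of the bubble. This gives (ii).

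So the restriction of $F$ is admissible, which contradicts $\CW$. Hence $\Dis(\CT_n)>L$ with high probability.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFGN} I.~Abraham, A.~Filtser, A.~Gupta, and O.~Neiman. Metric embedding via shortest path decompositions. \emph{SIAM J. Comput.}, 51, 2022. arXiv:1708.04073.

\bibitem{AHS} M.~Albenque, N.~Holden, and X.~Sun. Scaling limit of triangulations of polygons. \emph{Electron. J. Probab.}, 25, paper no.~135, 2020.

\bibitem{AKM} O.~Angel, B.~Kolesnik, and G.~Miermont. Stability of geodesics in the Brownian map. \emph{Ann. Probab.}, 45, 2017.

\bibitem{Bou} J.~Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. \emph{Israel J. Math.}, 52, 1985.

\bibitem{BDG} J.~Bouttier, P.~Di~Francesco, and E.~Guitter. Planar maps as labeled mobiles. \emph{Electron. J. Combin.}, 11, R69, 2004.

\bibitem{BG} J.~Bouttier and E.~Guitter. Planar maps and continued fractions. \emph{Comm. Math. Phys.}, 309, 2012.

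\bibitem{CKR} G.~Calinescu, H.~Karloff, and Y.~Rabani. Approximation algorithms for the $0$-extension problem. \emph{SIAM J. Comput.}, 34, 2005.

\bibitem{CHH} J.~Calvert, A.~Hammond, and M.~Hegde. Brownian structure in the KPZ fixed point. \emph{Ast\'erisque}, 441, 2023.

\bibitem{CP} M.~Carrasco~Piaggio. On the conformal gauge of a compact metric space. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 46, 2013.

\bibitem{CL} N.~Curien and J.-F. Le~Gall. First-passage percolation and local modifications of distances in random triangulations. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 52, 2019.

\bibitem{FRT} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. System Sci.}, 69, 2004.

\bibitem{GH} S.~Ganguly and A.~Hammond. The geometry of near ground states in Gaussian polymer models. \emph{Electron. J. Probab.}, 28, 2023.

\bibitem{Gui} E.~Guitter. The distance-dependent two-point function of triangulations: a new derivation from old results. \emph{Ann. Inst. Henri Poincar\'e D}, 4, 2017.

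\bibitem{KPR} P.~Klein, S.~Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{Proc. 25th ACM Symposium on Theory of Computing}, 1993.

\bibitem{Kri} M.~Krikun. Uniform infinite planar triangulation and related time-reversed critical branching process. \emph{J. Math. Sci.}, 131, 2005.

\bibitem{Mat} J.~Matou\v{s}ek. On embedding trees into uniformly convex Banach spaces. \emph{Israel J. Math.}, 114, 1999.

\bibitem{MQ} J.~Miller and W.~Qian. Geodesics in the Brownian map: strong confluence and geometric structure. arXiv:2008.02242.

\bibitem{MRY} J.~Miller, J.~Ransford, and F.~Yip. On the $\ell^2$ distortion of random triangulations. arXiv:2609.40138, 2026.

\bibitem{NR} I.~Newman and Y.~Rabinovich. A lower bound on the distortion of embedding planar metrics into Euclidean space. \emph{Discrete Comput. Geom.}, 29, 2003.

\bibitem{Rao} S.~Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. In \emph{Proc. 15th Symposium on Computational Geometry}, 1999.

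\end{thebibliography}

\end{document}
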